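# Weak amenability of groups acting on buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a locally compact group $G$ act properly on a building of bounded thickness. We show that $G$ is weakly amenable if the Coxeter system generated by the thick walls has no irreducible affine subdiagram of rank at least three. For unimodular cocompact $G$ this condition is necessary, even for the approximation property. The Cowling–Haagerup constant is one when that system is of type FC, a case which contains Fendler's theorem on Coxeter groups. For unimodular cocompact $G$ and all other types, it grows at least like the square root of the thickness.

**Résumé.** Nous caractérisons, par le diagramme de Coxeter des murs épais, la moyennabilité faible des groupes unimodulaires agissant proprement et cocompactement sur un immeuble. Nous minorons aussi leur constante de Cowling–Haagerup.

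## 1. Introduction

Let $G$ be a locally compact group and $A(G)$ its Fourier algebra. A kernel $K$ on a set $X$ is a *Schur multiplier* if $K(x,y)=\langle\xi(x),\eta(y)\rangle$ for bounded maps $\xi,\eta$ into a Hilbert space. Its norm $\|K\|$ is the infimum of $\sup\|\xi\|\cdot\sup\|\eta\|$. The algebra $M_0A(G)$ of completely bounded multipliers consists of the continuous $\varphi$ for which $\varphi(g^{-1}g')$ is a Schur multiplier, and the norms agree [BF].

The *Cowling–Haagerup constant* $\Lambda(G)$ is the infimum of all $C$ such that $1$ is a locally uniform limit of functions in $A(G)$ of multiplier norm at most $C$. The group is *weakly amenable* if $\Lambda(G)<\infty$ [CH]. The completion of $L^1(G)$ in the dual norm is a predual of $M_0A(G)$, and $G$ has the *approximation property* (AP) if $1$ lies in the weak\* closure of $A(G)$. Weak amenability implies AP [HK].

Fendler [Fe] proved that Coxeter groups have constant one, by extending the functions $r^{\ell(g)}$ to complex parameters; see also Januszkiewicz [Ja]. Guentner and Higson [GH] and Mizuta [Mi] extended this to proper actions on finite dimensional CAT(0) cube complexes. Ozawa [Oz1] proved that hyperbolic groups are weakly amenable.

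A Coxeter group is a thin building, so one may ask on which buildings Fendler's theorem survives. The results above cover cubical and hyperbolic buildings and their products. In the other direction, AP fails for simple groups of higher rank over non-archimedean local fields [LS, Li] and for uniform lattices on $\tilde A_2$-buildings [LSW]. To our knowledge the remaining types, and the exotic buildings of types $\tilde C_2$ and $\tilde G_2$, have not been treated.

We consider a building $\Delta$ of type $(W,S)$, with $S$ finite and with panels of bounded size. We assume that $S=S_0\sqcup S_1$, where panels with type in $S_0$ have two chambers and panels with type in $S_1$ have at least $q+1\ge3$. This includes the thick case and every chamber-transitive case.

The normal closure $W'$ of $S_1$ is a Coxeter group, the *thick Weyl group*. It equals $W$ for a thick building and is trivial for a thin one. A Coxeter system is *affine-free* if it has no irreducible affine subdiagram of rank at least three. It is of *type FC* if every subdiagram without a label $\infty$ is spherical. Type FC implies affine-free, and so does the absence of the labels $3$ and $4$.

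An action on $\Delta$ is called *proper* if it preserves the Weyl distance $\delta$ and has compact open chamber stabilisers. It is *uniform* if in addition $G$ is unimodular and has finitely many orbits of chambers. Our main result, Theorem 2, gives for uniform actions:

- $\Lambda(G)=1$ if $W'$ is of type FC;
- $c(W)\sqrt q\le\Lambda(G)<\infty$ if $W'$ is affine-free but not of type FC;
- $G$ fails AP if $W'$ is not affine-free.

The upper bounds hold for all proper actions. We also determine which split Kac–Moody groups over finite fields are weakly amenable.

For thick buildings the statement in type FC follows from [GH, Mi]. The upper bound in the affine-free case rests on Möbius inversion in the weak order, which takes the place of Mizuta's inclusion–exclusion over cubes. It uses theorems of Caprace and Mühlherr [CM] and of Osajda and Przytycki [OP]. The failure of AP follows the scheme of [LS, LSW], in which local estimates are summed to a Cauchy sequence. Our local estimate is new and does not depend on the type. The lower bound uses the small angles between panels, as in the proof of property (T) by Dymara and Januszkiewicz [DJ].

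Section 2 collects the analytical tools and Section 3 the geometry. In Section 4 we bound the kernels $z^d$, and in Section 5 we estimate averaging operators. Section 6 contains the main theorem.

## 2. Some analytical tools

Let $G$ act on a set $X$ with compact open stabilisers, and let $o\in X$. The first lemma is the usual analytic family argument, as in [Fe, Oz1].

**Lemma 1.** *Let $\psi:X\times X\to\mathbb Z_+$ be invariant, with all sets $\{y:\psi(o,y)\le n\}$ finite. Suppose that $\|z^\psi\|$ is bounded on each circle $|z|=\rho<1$, and that $\|r^\psi\|\le C$ for $0<r<1$. Then $\Lambda(G)\le C$.*

*Proof.* Cauchy's formula gives $\|1_{\psi=n}\|\le C_\rho\rho^{-n}$, so $r^\psi=\sum_n r^n1_{\psi=n}$ converges in norm. Evaluated at $(o,go)$, the partial sums are compactly supported and bi-invariant under $G_o$, hence lie in $A(G)$. Now let $r\to1$. ∎

The two norm hypotheses hold with $C=1$ for the combinatorial distance of a finite dimensional CAT(0) cube complex, in particular of a tree. Indeed $r^d$ is then positive definite and $\|1_{d=n}\|$ grows polynomially [Mi].

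For lower bounds, let $X$ be a connected locally finite graph preserved by $G$. Assume that $G$ is unimodular, with finitely many orbits $Gx_i$. For an invariant function $F$ put $\mathfrak m(F)=\sum_i p_iF(x_i)$, where the probabilities $p_i$ are inversely proportional to the Haar measures of the $G_{x_i}$. We use the *mass transport principle* [BLPS]: the row sums and the column sums of an invariant matrix of finite range have the same mean $\mathfrak m$.

A *test matrix* is a real invariant matrix of finite range. For an invariant kernel $K$ and a test matrix $Q$ put
$$\langle K,Q\rangle=\mathfrak m\Big(x\mapsto\sum_yK(x,y)Q(x,y)\Big),\qquad \|Q\|_*=\sup_{\|K\|\le1}|\langle K,Q\rangle|.$$
For test matrices $U,V$, mass transport gives
$$\langle K,UQV\rangle=\langle U^tKV^t,Q\rangle. \tag{1}$$
If $U,V$ are doubly stochastic, it follows that $\|UQV\|_*\le\|Q\|_*$. Likewise $\mathfrak m(UF)=\mathfrak m(F)$.

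For $x\in Gx_i$ let $\nu_x$ be the normalised Haar measure on $\{g:gx_i=x\}$. For $\varphi\in M_0A(G)$ the kernel
$$K_\varphi(x,y)=\iint\varphi(g^{-1}g')\,d\nu_x(g)\,d\nu_y(g')$$
is invariant, and $\|K_\varphi\|\le\|\varphi\|_{M_0A(G)}$. If $\varphi\in A(G)$, it tends to zero as $d(x,y)\to\infty$.

**Lemma 2.** *Let $Q_k$ be stochastic test matrices supported on pairs at distance at least $k$. If $(Q_k)$ is a Cauchy sequence for $\|\cdot\|_*$, then $G$ fails AP.*

*Proof.* The functionals $\varphi\mapsto\langle K_\varphi,Q_k\rangle$ are given by elements of $L^1(G)$ and converge in the predual of $M_0A(G)$. The limit vanishes on $A(G)$ and takes the value $1$ at the constant function $1$. ∎

**Lemma 3.** *Let $P$ be a stochastic test matrix, $L\ge1$, and $\xi$ a bounded Hilbert space valued function on $X$. Put $\xi_k=P^k\xi$ and*
$$V^\xi_k(x)=\sum_yP^L(x,y)\,\|\xi_k(y)-\xi_{k+L}(x)\|^2.$$
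*Then $\sum_{k=0}^{M-1}P^{M-k}V_k^\xi\le L\sup\|\xi\|^2$ pointwise, for every $M$.*

*Proof.* We have $V_k^\xi=P^L\|\xi_k\|^2-\|\xi_{k+L}\|^2$. So the $k$-th term is $\Phi_k-\Phi_{k+L}$, where $\Phi_k=P^{M+L-k}\|\xi_k\|^2$. The sum telescopes. ∎

## 3. Coxeter groups, their walls and their buildings

We use [AB] for standard facts. We identify a reflection with its wall and write $N_w$ for the set of walls separating $e$ from $w$. Thus $d(u,v)=\#(N_u\triangle N_v)$. In the weak order, $u\le v$ means $N_u\subset N_v$, and meets $u\wedge v$ exist. The *support* of $w$ is the set of letters in a reduced word for $w$.

A subset $J\subset S$ is *spherical* if $W_J$ is finite, and then $w_J$ denotes its longest element. It is *2-spherical* if all its labels $m_{st}$ are finite.

A Coxeter group of finite rank is virtually torsion-free. Since $W'$ may have infinite rank, in Lemma 4 and Proposition 1 we assume only that $W$ has a torsion-free normal subgroup of index at most $h$. Finite subgroups then have order at most $h$.

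Sort the reflections into *classes* according to their cosets. Two distinct reflections in one class have a product of infinite order, so their walls do not cross. In particular a 2-spherical set has at most $h$ elements, and its labels are at most $h$. The next lemma is essentially in [Fe, §3].

**Lemma 4.** *For $x\in W$, the set $N_x$ is a disjoint union of at most $h$ totally ordered sets, each of which meets every $N_a$, $a\le x$, in an initial segment. Hence at most $(2n+1)^h$ elements $b\le x$ lie within distance $n$ of a given $a\le x$.*

*Proof.* Let $a,b\le x$, $t\in N_a\setminus N_b$ and $t'\in N_b\setminus N_a$. Then $e,a,b,x$ occupy all four quadrants of $t,t'$, so these walls cross. Therefore the traces of the sets $N_a$ on any one class are nested. ∎

**Proposition 1.** *If $(W,S)$ is affine-free, there is $C_0$ such that*
$$\#(N_u\cap N_v)\le\ell(u\wedge v)+C_0\qquad(u,v\in W).$$

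*Proof.* Cancelling the common prefix, we may assume $u\wedge v=e$. Put $E=N_u\cap N_v$.

Suppose first that $S$ is finite. We use two theorems.

- By [CM], $W$ acts cocompactly on its Niblo–Reeves cube complex. The median of $e,u,v$ in this complex has inversion set $E$. So some $w\in W$ has $\#(N_w\triangle E)\le C_1$.
- By [OP, Proposition 4.1], every $g\in W$ has a prefix $p(g)\le g$ with $d(g,p(g))\le C_2$ and the following property. If a wall in $N_g$ is not separated from $g$ by another wall, then it does not belong to $N_{p(g)}$.

If $N_g\not\subset E$, choose $H\in N_g\setminus E$ nearest to $g$. A wall separating $g$ from $H$ would lie in $N_g$, hence in $E$, and this would force $H\in E$. So $H\notin N_{p(g)}$. Applying $p$ to $w$ at most $C_1$ times, we therefore reach a common prefix of $u$ and $v$, which is $e$. Thus $\#E\le C_1C_2+C_1$.

In general let $J$ be the union of the supports of the elements of $E$. We claim that $J$ is 2-spherical. Suppose that $s,t\in J$ and $m_{st}=\infty$. Consider the Bass–Serre tree of
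$$W=W_{S\setminus s}*_{W_K}W_{S\setminus t},\qquad K=S\setminus\{s,t\}.$$

Let $r\in E$. Minimal galleries from $e$ to $u$ and to $v$ both reach the subtree fixed by $r$. If this subtree is disjoint from the base edge $W_K$, both galleries meet the coset $gW_K\ne W_K$ which is the first edge towards it. The shortest element of that coset is then a nontrivial common prefix, which is impossible. So every $r\in E$ lies in $W_{S\setminus s}$ or in $W_{S\setminus t}$.

Since $s,t\in J$, the projection of $u$ on $W_{S\setminus t}$ involves $s$, and its projection on $W_{S\setminus s}$ involves $t$. So $u$ has a reduced word in which $s$ occurs before any $t$, and another in which $t$ occurs before any $s$. Braid moves cannot change this order. The claim follows.

Now $E=N_{u_J}\cap N_{v_J}$, where the projections $u_J,v_J\in W_J$ have trivial meet. There are only finitely many possible diagrams $J$, so the finite rank case applies with a uniform constant. ∎

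We return to the building $\Delta$ of the introduction and fix a chamber $o$. If $m_{st}$ is odd, then $s$-panels and $t$-panels are opposite in rank two residues, so $s$ and $t$ are both thin or both thick. Hence there is a retraction $\theta:W\to W_0=W_{S_0}$ killing $S_1$, with kernel $W'$.

By [BD, §1], $W'$ is a Coxeter group on
$$S'=\{usu^{-1}:u\in W_0,\ s\in S_1\}.$$
Its length function is the restriction of $\ell_1$, the number of letters from $S_1$ in a reduced word. The function $\ell_1$ is bi-invariant under $W_0$.

For $u\in W_0$ let $xu$ be the unique chamber with $\delta(x,xu)=u$. Then $\delta(xu,yv)=u^{-1}\delta(x,y)v$. Put $\theta(x)=\theta(\delta(o,x))$. Following a gallery, we find $\theta(\delta(x,y))=\theta(x)^{-1}\theta(y)$. The next lemma is a form of Scharlau's thick frame [Sc].

**Lemma 5.** *The set $\Delta'=\{x:\theta(x)=e\}$, with the restriction of $\delta$, is a building of type $(W',S')$. Its panels have the same sizes as the thick panels of $\Delta$.*

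*Proof.* Let $s'=usu^{-1}\in S'$. Then $\delta(y_1,y_2)=s'$ if and only if $\delta(y_1u,y_2u)=s$. For $w\in W'$ we have $\ell_1(ws')>\ell_1(w)$ if and only if $\ell(wus)>\ell(wu)$. So the building axioms for $s'$ at $y$ are those for $s$ at $yu$. ∎

Write $x'=x\theta(x)^{-1}\in\Delta'$ and let $d'$ be the gallery distance of $\Delta'$. Then
$$\delta(x',y')=\theta(x)\delta(x,y)\theta(y)^{-1},\qquad d'(x',y')=\ell_1(\delta(x,y)).$$
A group preserving $\delta$ acts on $\Delta'$ by $g\cdot x'=(gx)'$, possibly permuting the types.

Balls in $\Delta'$ may be infinite. We compensate for this with trees, which for $\Delta=W$ are those used in [Ja].

**Lemma 6.** *There is a kernel $\tau$ on $\Delta$, invariant under all automorphisms, which is a finite sum of pull-backs of tree metrics and for which all the sets*
$$\{y:\ d'(o,y')\le n,\ \tau(o,y)\le n\}$$
*are finite.*

*Proof.* The walls of $W_0$ in the $i$-th class are the edges of a tree $\mathcal T_i$, whose vertices are the regions they cut out. Let $f_i(x)$ be the region containing $\theta(x)$. The image under $\theta$ of a spherical residue is crossed by at most one wall of the class. So $f_i$ maps every spherical residue into a closed edge.

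Define a bipartite graph $\tilde{\mathcal T}_i$. Its vertices are the gallery-connected components of the preimages of vertices and of closed edges of $\mathcal T_i$. Its edges are the inclusions. Galleries map to paths, and every loop is homotopic to the image of a closed gallery. Closed galleries in a building are generated by those in spherical residues of rank at most two, and these map into stars. Hence $\tilde{\mathcal T}_i$ is a tree.

Let $\tau$ be the sum of the pulled-back metrics. Automorphisms permute the trees, because $\theta(gx)=\theta(go)\theta(x)$.

Suppose that $\tau(o,y)\le n$. Then $\ell(\theta(y))\le n$. For each $i$ there is also a gallery from $o$ to $y$ whose image under $f_i$ stays within distance $n$ of $f_i(o)$. Under $x\mapsto x'$, thin steps disappear and a step of type $s\in S_1$ at $x$ gets type $\theta(x)s\theta(x)^{-1}$. Every letter $s'$ in the support of $\delta(o,y')$ must occur among these types. So for each $i$ the set
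$$U=\{u\in W_0:u^{-1}s'u\in S_1\}$$
contains an element at $\mathcal T_i$-distance at most $n$ from $e$.

This set is a coset of a standard parabolic subgroup. Indeed, suppose $sw=ws_2$ with $s,s_2\in S_1$ and $w\in W_0$. Then $s_2=s$. In a word containing $s$ once, the only braid moves involving $s$ are commutations, so every letter of $w$ commutes with $s$.

The shortest element of $U$ is a prefix of all the others, so it has length at most $hn$. Thus only finitely many letters $s'$ can occur. Together with $d'(o,y')\le n$, this leaves finitely many $y$. ∎

## 4. Construction of a series of multipliers

In this section $\Delta$ is any building with panels of bounded size whose Weyl group is affine-free and has a torsion-free normal subgroup of index at most $h$. The rank may be infinite. The letter $C$ denotes constants depending only on $\Delta$.

**Theorem 1.** *Let $\kappa\le h$ be the largest number of pairwise commuting elements of $S$. Then*
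$$\|z^d\|\le C\left(\frac{|1-z|}{1-|z|}\right)^{\kappa}\qquad(|z|<1).$$

Fix a chamber $o$. Put $|x|=d(o,x)$, and write $a\le x$ if $a$ lies on a minimal gallery from $o$ to $x$. The map $\delta(o,\cdot)$ identifies $[o,x]$ isometrically with an interval in the weak order.

Let $D(a)$ be the right descent set of $\delta(o,a)$. It is spherical, and we denote by $k(a)\le\kappa$ its number of irreducible components. For $I\subset D(a)$ let $a_I$ be the projection of $o$ on the $I$-residue of $a$. Write $R_a$ for the $D(a)$-residue of $a$, and $a^-=a_{D(a)}$.

The chambers covered by $a$ are the $a_s$, and $a_I$ is the meet of the $a_s$ with $s\in I$. Hence $\sum_I(-1)^{\#I}1_{b\le a_I}=1_{b=a}$. This gives, for every function $F$, the Möbius inversion formula
$$F(x)=\sum_{a\le x}\ \sum_{I\subset D(a)}(-1)^{\#I}F(a_I).$$
Applying it in both variables to $z^{d(x,y)-|x|-|y|}$, we obtain
$$z^{d(x,y)}=\sum_{a\le x,\ b\le y}z^{d(x,a)}\,\Omega_z(a,b)\,z^{d(b,y)}, \tag{2}$$
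where $\Omega_z$ is the symmetric kernel given by
$$\Omega_z(a,b)=\sum_{J\subset D(b)}(-1)^{\#J}z^{d(b,b_J)}\omega_z(a,b_J),\qquad
\omega_z(a,y)=\sum_{I\subset D(a)}(-1)^{\#I}z^{d(a,a_I)+d(a_I,y)}.$$
Call the pair $(a,y)$ *active* if $\delta(a^-,\operatorname{proj}_{R_a}y)$ has support $D(a)$.

**Lemma 7.** *We have $|\omega_z(a,y)|\le C|1-z|^{k(a)}$ for $|z|\le 1$. If $(a,y)$ is not active, then $\omega_z(a,y)=0$.*

*Proof.* Put $D=D(a)$ and $c=\operatorname{proj}_{R_a}y$. The gate property gives $\omega_z(a,y)=z^{d(c,y)}\omega_z(a,c)$. The residue $R_a$ is the product of its irreducible factors. Accordingly $\omega_z(a,c)$ is a product of $k(a)$ polynomials of bounded degree and with bounded coefficients, each vanishing at $1$. This proves the estimate.

Suppose that $c$ lies in the $D'$-residue $R'$ of $a^-$, with $D'\subsetneq D$. The exponent
$$d(a,a_I)+d(a_I,c)=d(a,a^-)+d(a_I,c)-d(a_I,a^-)$$
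depends only on $\operatorname{proj}_{R'}a_I$. Identify $[a^-,a]$ with $W_D$ and put $I^*=w_DIw_D$. Then $a_I=w_{I^*}w_D$, whose inversions are the reflections of $W_D$ outside $W_{I^*}$. Its projection on $W_{D'}$ therefore depends only on $I^*\cap D'$. Adding or removing a fixed element of $D\setminus D'$ in $I^*$ cancels the terms in pairs. ∎

**Lemma 8.** *If $(a,y)$ is active, then $|a|+d(a,y)-|y|\le C$.*

*Proof.* Put $D=D(a)$ and
$$u=\delta(a^-,o),\qquad v=\delta(a^-,y),\qquad \gamma=\delta(a^-,\operatorname{proj}_{R_a}y),\qquad \pi=u\wedge v.$$
Then $\gamma\le v$. The element $u$ has no left descent in $D$, while the left descent set of $w_Du=\delta(a,o)$ is exactly $D$.

Apply Proposition 1 to $\pi$ and $\gamma$, with $v$ as origin. It gives $m$ with $\pi,\gamma\le m\le v$ and $\ell(m)\le\#(N_\pi\cup N_\gamma)+C_0$. So $d(\pi,m)\le h+C_0$.

Each $t\in N_\gamma$ lies in $W_D$, hence not in $N_\pi$. Its wall thus separates $\pi$ from $m$, and $d(\pi,t\pi)\le2(h+C_0)$. By activity these reflections generate $W_D$, a group of order at most $h$. Therefore $d(\pi,w_D\pi)\le C$.

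Since $\pi\le u$ and $w_D\pi\le w_Du$, the elements $\pi$ and $w_D\pi$ have no common left descent. Proposition 1 now gives
$$\ell(\pi)+\ell(w_D\pi)\le d(\pi,w_D\pi)+2C_0\le C.$$
A third application gives $\#(N_u\cap N_v)\le C$. The retraction $\delta(a^-,\cdot)$ does not increase distances, so
$$|y|\ge d(u,v)\ge|a^-|+d(a^-,y)-C.$$
As $d(a,a^-)\le h$, the lemma follows. ∎

**Lemma 9.** *For each $a$ there are at most $C$ chambers $b$ with $\Omega_z(a,b)\neq0$.*

*Proof.* If $\Omega_z(a,b)\ne0$, then by symmetry some pairs $(a,b_J)$ and $(b,a_I)$ are active. Adding the two inequalities of Lemma 8 gives $d(a,b)\le C$. This settles the case of finite rank.

In general, join $a^-$ to $b^-$ by a gallery of bounded length. By inserting the projection of $o$ on each panel, we may assume that consecutive chambers are comparable. Start with $m=a^-$, and at every downward step replace $m$ by its meet with the new chamber. By Proposition 1 this moves $m$ by at most $1+C_0$. We end with $m\le a^-,b^-$ and $d(m,a)\le C$. By Lemma 4 there are boundedly many such $m$ for a given $a$.

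Let $R$ be the smallest residue containing $m$ and $a$. It has bounded rank and contains all the $a_I$. It suffices to show that $b\in R$.

The residue $\operatorname{proj}_{R_b}R$ contains $\operatorname{proj}_{R_b}m=b^-$ and $\operatorname{proj}_{R_b}a_I$. By activity it is all of $R_b$, so the distance to $R$ is constant on $R_b$. If $b\notin R$, then $m\le\operatorname{proj}_Rb<b$. Some $b_s$ with $s\in D(b)$ is then closer to $R$ than $b$, a contradiction. ∎

**Lemma 10.** *For all $x,k,n$,*
$$\#\{a\le x:\ k(a)=k,\ d(a,x)\le n\}\le C(n+1)^k.$$

*Proof.* We may work in the thin building $W$, with $o=e$. For each irreducible spherical $K\subset S$ fix a reflection $t_K$ with support $K$. Let $\Theta(a)$ consist of the $k(a)$ walls $a^-t_K(a^-)^{-1}$, where $K$ runs over the components of $D(a)$.

These walls lie in $N_a\setminus N_{a^-}$. Each is therefore among the last $n+h$ elements of one of the ordered sets in Lemma 4. So $\Theta(a)$ takes at most $(h(n+h))^k$ values.

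Suppose that $\Theta(a)=\Theta(b)$. Each of these walls separates $a^-$ from $b$, hence from $\operatorname{proj}_{R_a}b$. So $(a,b)$ is active, and likewise $(b,a)$. By Lemma 8, $d(a,b)\le C$. By Lemma 4, each value of $\Theta$ is taken boundedly often. ∎

*Proof of Theorem 1.* By Lemma 7 and symmetry, the matrix
$$B(a,b)=\Omega_z(a,b)\,|1-z|^{-(k(a)+k(b))/2}$$
has bounded entries. By Lemma 9 its operator norm on $\ell^2(\Delta)$ is at most $C$. Put $\xi_x(a)=1_{a\le x}\,z^{d(x,a)}|1-z|^{k(a)/2}$. Then (2) reads
$$z^{d(x,y)}=\sum_{a,b}\xi_x(a)B(a,b)\xi_y(b).$$
Lemma 10 and summation by parts give
$$\|\xi_x\|^2\le C\sum_{k=0}^{\kappa}\frac{|1-z|^k}{(1-|z|^2)^k}.$$
Since $|1-z|\ge1-|z|$, the theorem follows. ∎

**Remark 1.** The exponent cannot be lowered in general. For the product of $\kappa$ copies of $\mathbb Z_2*\mathbb Z_2*\mathbb Z_2$, the formula of [HSS] shows that $\|z^d\|$ is comparable to $(|1-z^2|/(1-|z|^2))^\kappa$. In particular the constant in the linear bound of [Fe, Theorem 4] must be allowed to depend on $|z|$, as it does in the proof given there. This does not affect weak amenability.

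## 5. Averaging operators

In this section $G$ acts uniformly on a thick locally finite building $X$ of finite rank and 2-spherical type $(W,S)$. Thick generalised polygons have an order, so all $s$-panels have the same size $q_s+1$.

Let $T_w$ be the doubly stochastic matrix which averages over the chambers at Weyl distance $w$. Then $T_uT_v=T_{uv}$ when lengths add, and $T_s^2=q_s^{-1}+(1-q_s^{-1})T_s$.

**Proposition 2.** *If $(W,S)$ is irreducible affine of rank at least three, then $G$ fails AP.*

*Proof.* View the elements of $W$ as the alcoves of a reduced irreducible root system of rank at least two, with walls $\beta=j$, $j\in\mathbb Z$. For alcoves $a,c$ put $T(a,c)=T_{\delta(a,c)}$.

*Step 1: operators between spheres.* Fix an alcove $b$. For $o\in X$ put $X_a=\{x:\delta(o,x)=\delta(b,a)\}$, with the uniform probability measure. Let $I_{a,c}$ be the incidence matrix of the relation $\delta(x,y)=\delta(a,c)$ on $X_a\times X_c$.

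If $a'$ lies on a minimal gallery from $a$ to $c$, then $I_{a,c}=I_{a,a'}I_{a',c}$. Indeed, the retraction centred at $o$ maps a minimal gallery between related chambers to a minimal gallery of the same type from $a$ to $c$. By induction from adjacent alcoves, $I_{a,c}$ has constant row sums and constant column sums, independent of $o$. Normalising the rows gives contractions $M_{a,c}:L^2(X_c)\to L^2(X_a)$ with the same product rule.

Let $K(x,y)=\langle\xi(x),\eta(y)\rangle$ be invariant. Given $x,y$ with $\delta(x,y)=\delta(a,c)$, count the chambers $o$ for which $x\in X_a$ and $y\in X_c$. This number is a row sum of an incidence matrix centred at $x$, so it does not depend on the pair. Mass transport therefore gives
$$\mathfrak m\big(o\mapsto\langle\xi,M_{a,c}\eta\rangle_{L^2(X_a)}\big)=\langle K,T(a,c)\rangle. \tag{3}$$

Let $a,c$ be adjacent to a wall $H$, on the side not containing $b$, and let $\bar a,\bar c$ be their mirror images. Then $E_a=M_{a,\bar a}M_{\bar a,a}$ is an orthogonal projection. The product rule gives
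$$E_aM_{a,c}=M_{a,\bar a}M_{\bar a,c}=M_{a,\bar c}M_{\bar c,c}=M_{a,c}E_c. \tag{4}$$
Put $s=\delta(a,\bar a)$. Then $\langle\xi,E_aM_{a,c}\eta\rangle=\langle T_s\xi,M_{\bar a,c}\eta\rangle$. By (3) and (1), the mean of this expression is $\langle K,T_s^2T(a,c)\rangle$. Since
$$(1-T_s^2)T(a,c)=(1-q_s^{-1})\big(T(a,c)-T(\bar a,c)\big),$$
we obtain
$$\|T(a,c)-T(\bar a,c)\|_*\le2\sup_o\|(1-E_a)M_{a,c}\|. \tag{5}$$

*Step 2: a gap in each polygon.* Suppose that $a\ne c$ as above lie in an $\{s,t\}$-residue with $m=m_{st}\ge3$. Suppose also that $\delta(g,a)=ts$, where $g$ is the projection of $b$ on this residue. We claim that
$$\|(1-E_a)M_{a,c}\|\le\lambda, \tag{6}$$
with $\lambda<1$ depending only on $X$.

The operator is a direct sum over generalised $m$-gons of bounded size. These fall into finitely many isomorphism classes, so it suffices to show that the norm is less than one in each polygon.

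Work in the incidence graph. Let the edge $\{v_0,v_0'\}$ be the projection of $o$, with $v_0$ its $t$-panel. The chambers of $X_a$ correspond to the paths $(v_0,v_1,v_2)$ without backtracking and with $v_1\ne v_0'$. Those of $X_c$ correspond to the vertices $v$ opposite to $v_0$.

The alcove opposite to $g$ lies between $a$ and $c$. So $M_{a,c}$ is obtained by lifting functions isometrically to the chambers opposite to $\{v_0,v_0'\}$ and projecting. Norm one would give a function $f\ne0$ on $X_a$ with $E_af=0$, and a function $f'$ on $X_c$ with the same lift. This means that $f(v_0,v_1,v_2)=f'(v)$ whenever the path begins a geodesic from $v_0$ to $v$.

Two such paths with different $v_1$ form a path of length $4\le m+1$, which lies on a $2m$-cycle. The vertex opposite to $v_0$ on this cycle shows that $f$ takes the same value on both. There are at least two choices of $v_1$, so $f$ is constant. Then $E_af=0$ forces $f=0$, which proves (6).

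*Step 3: transport along a wall.* Write $a\preceq c$ if $\lfloor\beta(a)\rfloor\le\lfloor\beta(c)\rfloor$ for all positive roots $\beta$. Increasing sequences lie on minimal galleries. Let $a_0$ be the fundamental alcove, and put $a_p=a_0+p$ for a coweight $p$. Fix a simple root $\alpha$, and let $\mu$ be the sum of the fundamental coweights vanishing on $\alpha$. Thus $\beta(\mu)\ge1$ for all positive $\beta\neq\alpha$.

Choose a simple root not orthogonal to $\alpha$ and different from it. The two reflections generate a residue $R\ni a_0$ with $m\ge3$. Let $a^*$ be the other alcove of $R$ adjacent to the wall $\alpha=0$ on its positive side. Then $a^*\preceq a_0\preceq a^*+\mu$. Hence
$$a_p\preceq a^*+p+\mu\preceq a_{p+\mu}\preceq\dots\preceq a^*+p+n\mu\preceq a_{p+n\mu},$$
and all these alcoves are adjacent to the wall $\alpha=\alpha(p)$.

Let $g\in R$ be the alcove at distance two from $a^*$ on the negative side of $\alpha=0$. Choose $b$ far enough inside the chamber of the rank two root system containing $g$. Then $b$ projects to $g+p+j\mu$ on $R+p+j\mu$ for $1\le j\le n$.

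By (4), the operator $(1-E_{a_p})M_{a_p,a_{p+n\mu}}$ is the product of the corresponding operators for the $2n$ steps. All are contractions, and $n$ of them satisfy (6). By (5),
$$\|T(a_p,a_{p+n\mu})-T(\bar a_p,a_{p+n\mu})\|_*\le2\lambda^n. \tag{7}$$

*Step 4: a Cauchy sequence.* Let $\nu$ be the sum of the positive coroots and put $c_k=a_{k\nu}$. Let $a$ be any alcove, and $r$ the reflection in the wall $\alpha=\lfloor\alpha(a)\rfloor+1$.

Choose a coweight $p$ on this wall at which all other simple roots are large. Then $a\preceq\bar a_p$ and $ra\preceq a_p$. Moreover $T(a,\bar a_p)=T(ra,a_p)$, since $r\in W$. Every simple root takes the value $2$ at $\nu$, so $a_{p+k\mu}\preceq c_k$ for large $k$. For such $k$,
$$T(a,c_k)-T(ra,c_k)=T(a,\bar a_p)\big[T(\bar a_p,a_{p+k\mu})-T(a_p,a_{p+k\mu})\big]T(a_{p+k\mu},c_k).$$
By (7) this has norm at most $2\lambda^k$.

Two consecutive reflections of this kind move $a$ to $a+\alpha^\vee$. As $\nu$ is a sum of simple coroots, it follows that
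$$\|T(a_0-\nu,c_k)-T(a_0,c_k)\|_*=O(\lambda^k).$$
Translation by $\nu$ belongs to $W$, so $T(a_0-\nu,c_k)=T(a_0,c_{k+1})$. Thus $(T(a_0,c_k))_k$ is a Cauchy sequence, and Lemma 2 applies. ∎

**Proposition 3.** *If $W$ is infinite and $q=\min q_s$, then $\Lambda(G)\ge c\sqrt q$, where $c>0$ depends only on $(W,S)$.*

*Proof.* In this proof constants depend only on $(W,S)$. Let $e_s$ and $e_{st}$ be the projections which average over $s$-panels and over $\{s,t\}$-residues. The eigenvalues of generalised polygons [FH] give, on each such residue,
$$\|e_se_t-e_{st}\|\le q_s^{-1/2}+q_t^{-1/2}.$$
So the commutator $[e_s,e_t]$ has norm at most $4/\sqrt q$ there. Both it and its transpose annihilate constants.

Put $n=\#S$, $P=\frac1n\sum_se_s$ and $f(x)=\prod_{i=0}^{n-1}(x-i/n)$. If the idempotents $e_s$ commuted, $(1-P^2)f(P)$ would vanish. So this element is a linear combination, depending only on $n$, of terms $U[e_s,e_t]U'$, where $U,U'$ are products of the idempotents. We claim that for each such term and all $M$,
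$$\Big\|\sum_{k<M}P^kU[e_s,e_t]U'P^k\Big\|_*\le C/\sqrt q. \tag{8}$$

Let $K(x,y)=\langle\xi(x),\eta(y)\rangle$ be invariant, with $\|\xi\|,\|\eta\|\le1$. In the notation of Lemma 3, the function
$$F_k(x)=\big\langle U^t\xi_k(x),\,([e_s,e_t]U'\eta_k)(x)\big\rangle$$
is invariant. By (1), the pairing of $K$ with the $k$-th term is $\mathfrak m(F_k)=\mathfrak m(P^{M-k}e_{st}F_k)$. Moreover $|e_{st}F_k(x)|$ is at most $4/\sqrt q$ times the product of the standard deviations of $U^t\xi_k$ and $U'\eta_k$ on the $\{s,t\}$-residue of $x$.

Entrywise, $e_{st}\le2^m e_se_te_s\cdots$, with $m=m_{st}$ factors. Any product of at most $L$ idempotents is entrywise at most $n^LP^L$. So for a suitable $L$, both $e_{st}U^t$ and $e_{st}U'$ are at most $CP^L$. By Jensen's inequality the two variances are at most $CV_k^\xi(x)$ and $CV_k^\eta(x)$. Hence
$$|e_{st}F_k|\le Cq^{-1/2}(V_k^\xi+V_k^\eta).$$
Lemma 3, evaluated at the points $x_i$, proves (8).

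Summing the terms gives $\|f(P)-P^{2M}f(P)\|_*\le C/\sqrt q$. As $X$ is infinite, $P$ is a positive contraction of $\ell^2(X)$ without fixed vectors, so the entries of $P^j$ tend to zero. For $\varphi\in A(G)$ we let $M\to\infty$ and get
$$|\langle K_\varphi,f(P)\rangle|\le Cq^{-1/2}\|\varphi\|_{M_0A(G)}.$$
When $\varphi\to1$ locally uniformly, the left side tends to $f(1)>0$. ∎

## 6. Weak amenability

**Theorem 2.** *Let $\Delta$ be a building as in the introduction, with thick Weyl group $(W',S')$, and let $G$ act properly on $\Delta$.*

1. *If $(W',S')$ is affine-free, then $G$ is weakly amenable, and $\Lambda(G)$ is bounded in terms of $\Delta$. If $(W',S')$ is of type FC, then $\Lambda(G)=1$.*
2. *If the action is uniform and $(W',S')$ is not affine-free, then $G$ fails AP.*
3. *If the action is uniform and $(W',S')$ is not of type FC, then $\Lambda(G)\ge c\sqrt q$, where $c>0$ depends only on $(W,S)$.*

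*Proof.* (1) The kernel $\psi(x,y)=d'(x',y')+\tau(x,y)$ is invariant, and its balls are finite by Lemma 6. Theorem 1 applies to $\Delta'$, since $W'$ is a subgroup of $W$. The Schur norm is submultiplicative, so $\psi$ satisfies the hypotheses of Lemma 1.

In type FC, consider the cube complex whose vertices are the spherical residues of $\Delta'$ and whose cubes are the intervals for inclusion. This is the Davis realisation, so it is simply connected [Da, Chapter 18]. Its dimension is at most $h$.

The link of a residue of type $J$ is the join of a spherical building and the complex of all $I\subset S'\setminus J$ with $I\cup J$ spherical. Both are flag complexes, the second by the FC condition. So the cube complex is CAT(0). Its distance $d_\square$ is $G$-invariant, and $d'\le h\,d_\square$ on chambers. Replacing $d'$ by $d_\square$ in $\psi$ gives $\Lambda(G)=1$.

(2), (3) Choose $J\subset S'$ irreducible affine of rank at least three, respectively 2-spherical and not spherical. Let
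$$X=\{x\in\Delta:\delta(o,x)\in W'_J\}$$
be the $J$-residue of $o$ in $\Delta'$. An element of $G$ which maps one chamber of $X$ into $X$ preserves $X$. So the stabiliser of $X$ is open, hence unimodular, and has finitely many orbits on $X$.

Propositions 2 and 3 apply to this stabiliser. Passing to a closed subgroup preserves AP and does not increase $\Lambda$. Finally, there are only finitely many possible diagrams $J$, so $c$ depends only on $(W,S)$. ∎

For $\Delta=W$ the group $W'$ is trivial, and the theorem gives Fendler's result $\Lambda(W)=1$.

**Corollary 1.** *For a uniform action, weak amenability of $G$, AP for $G$ and affine-freeness of $W'$ are equivalent. If $q>c^{-2}$, then $\Lambda(G)=1$ if and only if $W'$ is of type FC.*

**Corollary 2.** *A split minimal Kac–Moody group over a finite field is weakly amenable if and only if its Weyl group is affine-free. Otherwise it fails AP.*

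*Proof.* The group acts properly on the product of its two buildings, which is thick of type $W\times W$. This gives sufficiency.

Let $J$ be irreducible affine of rank at least three. The Levi subgroup of type $J$ acts with finite kernel on a pair of opposite $J$-residues. Since $W_J$ has polynomial growth, its image is a lattice in the product of its closures in the two automorphism groups [Re]. These closures are chamber-transitive and generated by compact subgroups, hence unimodular. They fail AP by Proposition 2.

AP passes to closed subgroups, to quotients by finite normal subgroups, and from a lattice to the ambient group [HK]. So the Kac–Moody group fails AP. ∎

**Remark 2.** For small $q$ and affine-free types other than FC, we do not decide when $\Lambda(G)=1$. The thickness is known to matter here for related properties: in compact hyperbolic type it decides between property (T) and the Haagerup property [CLT]. Lemma 3 does give the following obstruction.

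*An infinite discrete group $\Gamma$ with property (T) has $\Lambda(\Gamma)>1$.*

Let $P$ be a lazy symmetric random walk on a Cayley graph of $\Gamma$, and put $D=1-P^2$. By [Oz2] there are $\sigma>0$ and finitely many test matrices $Q_i$ with
$$D^2-\sigma D=\sum_iQ_i^tQ_i.$$
Their row sums necessarily vanish.

Let $\varphi\in A(\Gamma)$ have multiplier norm less than $1+\varepsilon$, with $\operatorname{Re}\varphi(e)>1-\varepsilon$. Write $K_\varphi=\langle\xi,\eta\rangle$ with $\|\xi\|^2,\|\eta\|^2\le1+\varepsilon$. Then $\zeta=\xi-\eta$ satisfies $\|\zeta\|^2\le4\varepsilon$. For $L$ large enough and every $x$,
$$\operatorname{Re}\langle K_\varphi,P^kQ_i^tQ_iP^k\rangle=\operatorname{Re}\langle Q_i\xi_k(x),Q_i\eta_k(x)\rangle\ge-\tfrac14\|Q_i\zeta_k(x)\|^2\ge-CV_k^\zeta(x).$$
Average in $x$ with $P^{M-k}$ and sum over $i$ and $k<M$. Lemma 3 gives
$$\operatorname{Re}\langle K_\varphi,(1-P^{2M})(D-\sigma)\rangle\ge-C'\varepsilon.$$
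If $\Lambda(\Gamma)<1+\varepsilon$, we may let $M\to\infty$ and then $\varphi\to1$. This yields $\sigma\le C'\varepsilon$, so $\Lambda(\Gamma)\ge1+\sigma/C'$.
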